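\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\CP}{\mathbf{CP}}
\newcommand{\eps}{\varepsilon}
\newcommand{\qed}{\hspace*{\fill}$\Box$\medskip}
\newcommand{\st}[1]{\medskip\noindent{\bf #1}\ }
\newcommand{\pf}[1]{\medskip\noindent{\it #1}\ \ }

\begin{document}
\begin{center}
{\large\bf On the classification of five-manifolds\\ of positive bi-Ricci curvature}

\medskip
Claude. Autonomous unpublished manuscript
\end{center}

\noindent Table of Contents\\
1 Introduction\\
2 The classification\\
3 Slices and cobordisms\\
4 Blowing up along curves\\
5 Caps\\
6 Positive $h$-cobordisms\\
7 Decomposition of five-manifolds

\section{Introduction}

Bi-Ricci curvature was introduced by Shen and Ye in [ShY1]. For orthonormal vectors $v,w$ it is
$$BRc(v,w)=Ric(v)+Ric(w)-K(v,w),$$
where $K$ is the sectional curvature. In [ShY2] they drew topological consequences from their estimates for stable minimal hypersurfaces, showed that $BRc>0$ survives connected sums, and raised the problem of classifying the manifolds which admit such metrics. In dimension three $BRc$ is half the scalar curvature, and the answer follows from Perelman's work. The condition has since found important uses [BHJ], [CLMS], and further restrictions have been obtained [X], [AX], [Sw].

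Much less has been learned about existence. The surgery method of [GL], [ScY] stops at connected sums, because $S^k\times\R^2$ contains a plane of zero bi-Ricci curvature. Moreover, from dimension four on, neither of the conditions $Ric>0$ and $BRc>0$ implies the other.

In this paper we solve the classification problem in dimension five, the largest one treated in [ShY1], for torsion-free fundamental groups. Such a closed manifold admits positive bi-Ricci curvature if and only if its fundamental group is free and it admits positive scalar curvature. This also classifies arbitrary closed five-manifolds up to finite coverings. The necessity of the two conditions follows from known results. Their sufficiency is our contribution.

The main geometric step is that a five-manifold of positive bi-Ricci curvature can be blown up along an {\it arbitrary} arc. No smallness or symmetry of the given metric is required. A suitable warping of the direction of the arc allows the normal spheres to collapse, after which a copy of $\CP^2$ or $S^2\times S^2$ can be inserted in each normal disc. The second step uses such arcs to realize every automorphism of the intersection form of certain four-manifolds by an $h$-cobordism of positive bi-Ricci curvature. The last step cuts a five-manifold with free fundamental group into two standard pieces, and joins them by one of these $h$-cobordisms.

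Several tools come from the study of positive Ricci curvature. Gluing along convex boundaries and the use of caps go back to Perelman [P]; see also [Bu], [Me], [RW]. Our caps are made by Cheeger's method [Ch], and the use of plumbing follows [SY], [R]. Power-law warpings over many scales occur in [HNW], where an additional collapsed sphere supplies the curvature. That warping gives extra freedom for bi-Ricci curvature was shown by the examples of Xu [X]. The topological part follows Barden [Ba] and Wall [W1], [W2], and rests on a theorem of Kreck [K].

\section{The classification}

All manifolds are smooth. The trivial group counts as a free group.

\st{Theorem 1} {\it Let $M$ be a closed connected five-manifold with torsion-free fundamental group. The following are equivalent.

\noindent (1) $M$ admits a metric of positive bi-Ricci curvature.

\noindent (2) $\pi_1(M)$ is free and $M$ admits a metric of positive scalar curvature.

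\noindent (3) $\pi_1(M)$ is free, and either $w_2(M)\neq0$ or every closed simply connected hypersurface of $M$ has signature zero.}

\st{Corollary 1} {\it A closed connected five-manifold has a finite covering of positive bi-Ricci curvature if and only if its fundamental group is virtually free and some finite covering admits positive scalar curvature.}

\st{Corollary 2} {\it Every closed simply connected five-manifold admits positive bi-Ricci curvature. So does every bundle over the circle whose fibre is a closed simply connected four-manifold which is non-spin or has signature zero.}

\st{Remark 1} Thus $S^1\times X$ admits positive bi-Ricci curvature when $X$ is a quintic surface, although $X$ does not even admit positive scalar curvature. It admits none when $X$ is a $K3$ surface.

\medskip
We give the easy implications now. The implication (3)$\Rightarrow$(1) is proved in Section 7.

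\pf{Proof of (1)$\Rightarrow$(2)$\Rightarrow$(3)} Positive bi-Ricci curvature implies positive scalar curvature. By Xu [X], a complete simply connected five-manifold with $BRc\geq\lambda>0$ has finite Urysohn 1-width. A closed manifold whose universal cover has this property has virtually free fundamental group [CLL]. A finitely generated, torsion-free, virtually free group is free [St]. This gives (2).

Assume (2) and $w_2(M)=0$. A closed simply connected hypersurface $X$ lifts to the orientation cover $\hat M$, which is spin, and $3\,{\rm sign}(X)=\langle p_1(\hat M),[X]\rangle$. The class $[X]$ is a sum of classes of smooth two-sided stable minimal hypersurfaces. These are spin and admit positive scalar curvature [ScY], so their signatures vanish by the Lichnerowicz theorem. Hence ${\rm sign}(X)=0$. \qed

\pf{Proof of the corollaries} The first step of the above proof does not use the absence of torsion. Corollary 1 therefore follows by passing to a finite covering with free fundamental group. For Corollary 2 we check (3). If $M$ is simply connected, then $H_4(M)=0$. For a bundle with non-spin fibre, $w_2(M)\ne0$. In the remaining case a simply connected hypersurface lifts to the infinite cyclic cover, where it is homologous to a multiple of the fibre. \qed

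\section{Slices and cobordisms}

Bi-Ricci curvature is the restriction to unit vectors $v\wedge w$ of a quadratic form on $\Lambda^2$, which depends linearly on the curvature tensor. If the curvature operator is diagonal in a basis $e_i\wedge e_j$, then so is this form. Its entry $BRc(e_i,e_j)$ is the sum of $K(e_k,e_l)$ over the pairs $k<l$ which meet $\{i,j\}$.

\st{Observation 1} If $K\geq0$, then $BRc(v,w)\geq\max\{Ric(v),Ric(w)\}$. So $BRc>0$ if, in addition, the kernel of $Ric$ has dimension at most one.

\st{Definition 1} Let $X$ be a closed connected oriented four-manifold, or an orbifold with isolated singularities $\R^4/\{\pm1\}$. Let $g$ be a metric and $u$ a positive function on $X$. We call $(X,g,u)$ a {\it slice} if $g+u^2ds^2$ has positive bi-Ricci curvature on $X\times\R$. If $u$ is not mentioned, it is 1.

\medskip
For a slice, $BRc(v,u^{-1}\partial_s)=Ric_g(v)-u^{-1}\Delta u$ is the conformal Ricci curvature of [ShY2], with factor $u$ and weight 1. By Observation 1, a metric with $K\ge0$ and $Ric>0$ defines a slice.

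\st{Definition 2} A {\it positive cobordism} is a compact five-manifold or orbifold of positive bi-Ricci curvature whose metric has the form $g+u^2ds^2$ near each boundary component. Two slices are {\it equivalent}, $X\approx X'$, if they are joined by an oriented positive cobordism diffeomorphic to $X\times[0,1]$.

\medskip
Positive cobordisms can be glued along a common slice. In particular, a boundary slice can be replaced by an equivalent one without changing the diffeomorphism type of the cobordism.

\st{Lemma 1} {\it The members of a continuous path of slices are equivalent.}

\pf{Proof} Positivity is an open condition, so we may take the path $(g_t,u_t)$, $0\le t\le1$, to be smooth and constant near its ends. As $L\to\infty$, the metric $g_{s/L}+u_{s/L}^2ds^2$ approaches $g_t+u_t^2ds^2$ in $C^2$ near $s=Lt$, uniformly in $t$. \qed

Next we smooth corners. Consider a five-dimensional metric $dt^2+g_t$ on $\Sigma\times J$. Suppose that $g_t$ is continuous in $t$, and smooth on each of the closed intervals into which $J$ is divided by interior points $t_1,\dots,t_N$. Put $D_i=g'(t_i-)-g'(t_i+)$, and let $\mu_1\le\dots\le\mu_4$ be its eigenvalues. We say that the {\it crease} at $t_i$ is {\it convex} if
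\begin{equation}\label{crease}
\mu_1+\mu_2\geq c\,|D_i|
\end{equation}
for a constant $c>0$. The case $D_i=0$ is allowed. If two manifolds are glued along isometric boundaries, $D_i$ is twice the sum of their second fundamental forms. Our convention makes that of a Euclidean ball positive.

\st{Lemma 2} {\it Suppose that $BRc\geq\lambda>0$ on each piece and that the creases are convex. Then mollification of $g_t$ in $t$ at any small scale $\delta$, cut off near $\partial J$, gives a smooth metric with $BRc>0$. The bound on $\delta$ depends only on $\lambda,c,N$, on bounds for the pieces and their derivatives, and on the distance from the creases to $\partial J$.}

\pf{Proof} Let $\varphi$ be an even smooth probability density supported in $[-1,1]$ and nonincreasing on $[0,1]$. Put $\varphi_\delta(t)=\delta^{-1}\varphi(t/\delta)$ and $\bar g=\varphi_\delta*g$. Then $\bar g'=\varphi_\delta*g'$, and $\bar g''$ is the mollified piecewise second derivative minus $\sum\varphi_\delta(t-t_i)D_i$.

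The curvature tensor $R$ of $dt^2+g_t$ contains $g''$ only through the term $-\frac12g''_{jk}$ in $R_{tjtk}$. Otherwise it is affine in the $\Sigma$-derivatives of $g'$ and at most quadratic in $g'$, with coefficients which are Lipschitz in $t$. Mollification commutes with a quadratic expression up to the variance of $g'$. With $\theta_i=\int_{-\infty}^{t-t_i}\varphi_\delta$, this gives
$$\bar R=\varphi_\delta*R+\sum\varphi_\delta(t-t_i)S_i+O\Big(\sum\theta_i(1-\theta_i)|D_i|^2\Big)+O(\delta),$$
where $S_i$ is the curvature tensor whose only independent components are $(S_i)_{tjtk}=\frac12(D_i)_{jk}$. The bi-Ricci form of $S_i$ has entries $\frac12(\mu_j+\mu_k)$ and $\frac12\sum\mu_j$, so it is at least $\frac c2|D_i|$. The monotonicity of $\varphi$ gives $\theta_i(1-\theta_i)\leq\delta\varphi_\delta(t-t_i)$. Therefore
$$\overline{BRc}\geq\lambda-C\delta+\sum\varphi_\delta(t-t_i)|D_i|\Big(\frac c2-C\delta\Big)>0$$
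for small $\delta$. Away from the creases $\bar g\to g$ in $C^2$, so the cutoff is harmless. \qed

Mollification preserves the form $g+u^2ds^2$. Hence a slice with convex creases determines an equivalence class of smooth slices. This class is constant along a continuous family in which the quantities in Lemma 2 are uniformly controlled. Since the distances between creases are not among those quantities, {\it creases may merge} in such a family.

\st{Lemma 3} {\it Let $B$ be a compact three-manifold of positive scalar curvature. Consider an $S^2$-bundle over $B$ with a connection, whose structure group preserves a positively curved metric $h$ on $S^2$. The connection metric with fibre $\delta^2h$ has $BRc>0$ for small $\delta$, uniformly for compact families of such data.}

\pf{Proof} The fibres are totally geodesic. By O'Neill's formulas [Be, Chapter 9], the curvature tensor in orthonormal frames is that of the fibre, of size $\delta^{-2}$, plus bounded terms. On horizontal bivectors the bi-Ricci form converges to that of $B$, which is half its scalar curvature. On their orthogonal complement it is $\delta^{-2}K_h+O(1)$. The mixed terms are bounded. \qed

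Apply this to $B=S^2\times[0,1]$. The two $SO(3)$-bundles over the round $S^2$, with small round fibres, give slices $Y_0=S^2\times S^2$ and $Y_1=\CP^2\#(-\CP^2)$. By Lemma 1 their classes do not depend on the connection or on the radii. The class of $Y_0$ contains all products of two round spheres.

\st{Observation 2} The disc $D^5$, and $S^5$ with three discs removed, are positive cobordisms with round boundary slices. For the first, use a concave rotational profile and Observation 1. The second is a case of [ShY2, Lemma 6], and can be seen directly. Replace a ball of radius $r$ in $S^5$ by $d\rho^2+a^2g_{S^4}$, where
$$a'^2=1-(a_0/a)^{1/2},\qquad a_0=\sin^5r,\qquad a_0\le a\le\sin r,$$
and continue by a cylinder. Both creases have $D=0$. If $k=(1-a'^2)/a^2$, the radial sectional curvatures are $-k/4$, and the entries of $BRc$ are $2k$ and $9k/2$. Likewise, $S^3$ with three discs removed has a metric of positive scalar curvature with round cylindrical ends [GL].

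\section{Blowing up along curves}

Let $\Gamma$ be $\{1\}$ or $\{\pm1\}$, acting on $\R^4$.

\st{Definition 3} A {\it cap of type $\Gamma$} is a compact triple $(C,g,u)$ as in Definition 1, but with strictly convex boundary isometric to the unit $S^3/\Gamma$, and with $u=1$ near the boundary. We denote by $D_\Gamma$ the unit hemisphere $S^4_+$ divided by $\Gamma$, and write $D$ if $\Gamma$ is trivial.

\medskip
If $C,C'$ are caps of type $\Gamma$, then $C\cup C'$ and $C\cup D_\Gamma$ are slices with a convex crease. The orientation-preserving isometry group of $S^3/\Gamma$ is connected, so the orientations determine their classes.

\st{Theorem 2} {\it Let $W$ be a positive cobordism and $\gamma\subset W$ an embedded arc with endpoints in $\partial W$. Suppose that $\gamma$ is tangent to $\partial_s$ near $\partial W$ and has a neighbourhood $\gamma\times\R^4/\Gamma$. Let $C$ be a cap of type $\Gamma$. Then the space obtained by replacing $\gamma\times D^4/\Gamma$ by $\gamma\times C$ is a positive cobordism.

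The boundary slices are changed only near the endpoints. The change depends only on $C$, the slice near the endpoint, a frame there, and a small parameter $\tau$, and it is continuous in $\tau$.}

\pf{Proof} All steps are $\Gamma$-invariant, so we work in a uniformizing chart. Choose an orthonormal normal frame along $\gamma$, constant near the ends. Let $(s,x)$ be the Fermi coordinates and $r=|x|$. The metric $G$ agrees with $G_0=ds^2+|dx|^2$ along $\gamma$. Fix a cutoff function $\chi$ equal to 1 on $[0,\frac12]$ and to 0 on $[1,\infty)$. Put
$$\eps=\tau^3,\qquad G'=G+\chi(r/\tau^4)(G_0-G),\qquad \phi=-\eps\,\chi(r/\tau)\ln(r/\tau).$$
We first show that $\tilde G=e^{2\phi}G'$ has $BRc>0$ off $\gamma$ for small $\tau$.

In dimension five, for $G'$-orthonormal $v,w$, the conformal transformation law reads
\begin{equation}\label{conf}
e^{2\phi}\widetilde{BRc}=BRc'-2(\phi_{vv}+\phi_{ww})-2\Delta\phi+2(\phi_v^2+\phi_w^2)-5|\nabla\phi|^2.
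\end{equation}
For $r\geq\tau/2$ we have $G'=G$ and $\|\phi\|_{C^2}=O(\tau)$, so positivity persists. Now let $r\le\tau/2$. Since $G'-G_0=O(r)$ and $G'$ has bounded first derivatives, the Hessian of $\ln r$ is
$$r^{-2}\,{\rm diag}(-1,1,1,1,0)+O(r^{-1}).$$
Thus the terms of (\ref{conf}) containing $\phi$ add up to at least
$$(2\eps-5\eps^2-O(\eps r))\,r^{-2}\geq\eps r^{-2}.$$
For $r\geq\tau^4$ we have $BRc'>0$. For $r\leq\tau^4$ we have $BRc'=O(\tau^{-4})$, while $\eps r^{-2}\geq\tau^{-5}$. This proves positivity.

On $r\leq\tau^4/2$, the substitution $t=\tau^\eps r^{1-\eps}/(1-\eps)$ gives
$$\tilde G=dt^2+a^2g_{S^3}+u^2ds^2,\qquad a=\frac t{1+\eta},\quad u={\rm const}\cdot t^{-\eta},\quad \eta=\frac\eps{1-\eps}.$$
Let $t_1$ correspond to $r=\tau^4/4$. For $t\leq t_1$, keep $u$ and replace $a$ by
$$a(t)=\frac{t_1}{1+\eta}\Big(\frac t{t_1}\Big)^{1+\beta},\qquad\beta=\eta/4.$$
The curvature operator is diagonal. With $\theta,\theta'$ denoting spherical directions,
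$$t^2K_{ts}=-\eta(1+\eta),\qquad t^2K_{t\theta}=-\beta(1+\beta),\qquad t^2K_{s\theta}=\eta(1+\beta),$$
$$t^2K_{\theta\theta'}=t^2a^{-2}-(1+\beta)^2\geq(1+\eta)^2-(1+\beta)^2\geq\tfrac32\eta.$$
Up to errors $O(\eta^2)$, the entries of $t^2BRc$ therefore satisfy
$$\begin{array}{ll}
(t,s):&t^2(K_{ts}+3K_{t\theta}+3K_{s\theta})\geq\frac54\eta,\\[3pt]
(t,\theta):&t^2(K_{ts}+3K_{t\theta}+K_{s\theta}+2K_{\theta\theta'})\geq\frac94\eta,\\[3pt]
(s,\theta):&t^2(K_{ts}+K_{t\theta}+3K_{s\theta}+2K_{\theta\theta'})\geq\frac{19}4\eta,\\[3pt]
(\theta,\theta'):&t^2(2K_{t\theta}+2K_{s\theta}+3K_{\theta\theta'})\geq6\eta.
\end{array}$$
They are positive for small $\tau$. The crease at $t_1$ has eigenvalues $0$ and $2\beta/t_1$, the latter three times, so it is convex.

Let $\kappa\in(0,1)$ be a lower bound for the second fundamental form of $\partial C$. Since $a'\to0$ as $t\to0$, there is $t_0<t_1$ with $a'(t_0)=\kappa/2$. Replace the region $t\leq t_0$ by $\gamma\times C$, with the metric
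$$a(t_0)^2g_C+u(t_0)^2u_C^2\,ds^2.$$
It has $BRc>0$, being locally homothetic to $g_C+u_C^2ds^2$. At the new crease, the sum of the second fundamental forms is at least $\kappa/(2a(t_0))$ in the spherical directions, and equals $\eta/t_0$ in the direction of $s$. Lemma 2 now gives a smooth metric. Near $\partial W$, every step is independent of $s$ and preserves the form $g+u^2ds^2$. \qed

We call this {\it blowing up $\gamma$ by $C$}, and write $X\#C$ for the modified slice. With boundary orientations, one endpoint receives $C$ and the other receives $-C$. By Lemma 1, the class of $X\#C$ is independent of $\tau$. Applying Theorem 2 to a product cobordism shows that
\begin{equation}\label{funct}
X\approx X'\quad\Longrightarrow\quad X\#C\approx X'\#C .
\end{equation}
It also shows that the choice of the regular point and of the oriented frame is immaterial. For $\Gamma=\{\pm1\}$ we only use slices with a single singular point. Blow-ups at distinct points commute.

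The next lemma allows a small cap to grow until it is half of the slice.

\st{Lemma 4} {\it For caps $C,C'$ of type $\Gamma$, we have $(C'\cup D_\Gamma)\#C\approx C'\cup C$.}

\pf{Proof} Blow up at the centre of $D_\Gamma$, leaving the creases unsmoothed. The result consists of $C'$, a rescaled $C$, and a rotationally symmetric neck
$$d\rho^2+a(\rho)^2g_{S^3}+u(\rho)^2ds^2,\qquad\rho_0\le\rho\le\rho_1,$$
running from $\partial C$ to $\partial C'$. The formulas above give $a'\geq0$ and $|au'/u|=O(\eps)$ on the whole neck.

For $\rho\in[\rho_0,\rho_1]$, discard everything beyond the level $\rho$. Attach $C'$ there, with its metric multiplied by $a(\rho)^2$ and its function by $u(\rho)$. Let $\kappa'>0$ bound the second fundamental form of $\partial C'$ from below. At this crease the sum of the second fundamental forms is at least $\kappa'/a$ in the three spherical directions, and is $O(\eps)/a$ in the remaining one. Fix $\tau$ small. Then (\ref{crease}) holds uniformly in $\rho$. Letting $\rho$ decrease from $\rho_1$ to $\rho_0$ gives a family of creased slices which ends at a rescaling of $C'\cup C$. Lemmas 1 and 2 apply. \qed

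Suppose a piece satisfies Definition 3 except that its boundary is totally geodesic. A small conformal change of $g$, equal to the identity on the boundary, turns it into a cap with umbilic boundary. Along this change the creases in unions of such pieces remain uniformly convex, so the classes of the unions are unchanged. Taking for $C'$ such a perturbation of $D$, we obtain from Lemma 4
\begin{equation}\label{sphere}
S^4\#C\approx D\cup C
\end{equation}
for every cap $C$ of type $\{1\}$.

\section{Caps}

\st{Proposition 1} {\it There are smooth caps $P$ and $Q$ of type $\{1\}$ such that $P$ is the Hopf disc bundle and
$$S^4\#P\approx\CP^2,\qquad S^4\#P\#(-P)\approx Y_1,\qquad S^4\#Q\approx Y_0.$$
Here $\CP^2$ carries the Fubini--Study metric.}

\medskip
The cap $Q$ will come from the weighted projective plane $\CP^2(1,1,2)$, decomposed in two different ways. Let $w=(w_1,w_2,w_3)$ be one of $(1,1,1)$, $(1,1,2)$, $(1,2,1)$, and let $\Gamma$ have order $w_3$. Let the circle act with weights $w_1,w_2$ on the unit hemisphere $S^4_+\subset{\bf C}^2\times\R$, with Killing field $\xi$. Let it act with weight $w_3$ on the hemisphere $S^2_+(b)$ of radius $b$. Writing $h_0$ for the round metric on $S^4_+$, put
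$$h_\lambda=h_0+\lambda\,\frac{h_0(\xi,\cdot)^2}{w_3^2b^2-h_0(\xi,\xi)},\qquad0\leq\lambda\leq1.$$
Fix $b$ so large that all these metrics have positive curvature. The boundary $S^3$ is totally geodesic for each of them.

Passing to the quotient $(S^4_+\times S^1(b))/S^1=S^4_+/\Gamma$ leaves the orthogonal complement of $\xi$ unchanged. It replaces $m=|\xi|^2$ by $mw_3^2b^2/(m+w_3^2b^2)$. Hence for $\lambda=1$ the quotient is exactly $D_\Gamma$. Define
$$C_w=\big((S^3,h_1)\times S^2_+(b)\big)/S^1.$$
Its boundary is the unit $S^3/\Gamma$ and is totally geodesic. It is smooth, except that $C_{(1,2,1)}$ has one singular point $\R^4/\{\pm1\}$.

\st{Lemma 5} {\it (1) $C_w$ has $K\geq0$ and $Ric>0$.

\noindent (2) $C_w\cup D_\Gamma\approx\CP^2(w)$, the quotient of the round $S^5$ by the circle acting with weights $w$.

\noindent (3) The double of $C_{(1,1,1)}$ is equivalent to $Y_1$, and that of $C_{(1,1,2)}$ to $Y_0$.}

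\pf{Proof} (1) O'Neill's formula gives $K\geq0$. Let $(v_1,v_2)$ be a nonzero horizontal vector. If $v_1\neq0$, choose a nonzero $v_1'\in TS^3$ orthogonal to $v_1$ and $\xi$. If $v_1=0$, choose a horizontal vector whose second component is independent of $v_2$; this is possible because $\xi$ has no zeros on $S^3$. In each case we get a horizontal plane of positive curvature containing $(v_1,v_2)$. So $Ric>0$. This argument applies for all $\lambda\in[0,1]$ and, when $\lambda=0$, for all $b>0$.

(2) The union is the quotient of $S^5=(S^4_+\times S^1)\cup(S^3\times S^2_+)$. Decrease $\lambda$ to 0. The two quotient pieces keep $K\geq0$ and $Ric>0$, and the crease has $D=0$. The metric on $S^5$ is now
$$d\rho^2+p(\rho)^2g_{S^3}+q(\rho)^2d\vartheta^2,\qquad0\le\rho\le\tfrac\pi2(1+b),$$
with $p,q$ concave, of class $C^1$, and $p'\geq0\geq q'$. Interpolate linearly between $(p,q)$ and the profile of the round sphere of radius $1+b$. The sectional curvatures
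$$-p''/p,\qquad-q''/q,\qquad(1-p'^2)/p^2,\qquad-p'q'/(pq)$$
become positive at once, and the crease keeps $D=0$. Pass to the quotients and apply Lemmas 1 and 2.

(3) The double of $C_{(1,1,j)}$ is $(S^3\times S^2(b))/S^1$. Decrease $\lambda$ to 0, and then decrease $b$. By (1) this is a path of slices. The quotient is now the $S^2$-bundle associated with the $j$-th power of the Hopf bundle, with a connection metric. Its fibre metric is $b^2$ times a metric which converges smoothly to the round one as $b\to0$. By Lemma 3 we can deform the fibre to be round. The bundle is trivial as an $SO(3)$-bundle exactly when $j$ is even. \qed

\pf{Proof of Proposition 1} Perturb the $C_w$ into caps as at the end of Section 4. Put $P=C_{(1,1,1)}$. Then $S^4\#P\approx D\cup P\approx\CP^2$ by (\ref{sphere}) and Lemma 5. By Lemmas 4 and 5,
$$Y_1\approx P\cup(-P)\approx(P\cup D)\#(-P)\approx S^4\#P\#(-P).$$
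Next let $C=C_{(1,1,2)}$ and $C'=C_{(1,2,1)}$. The orbifolds $\CP^2(1,1,2)$ and $\CP^2(1,2,1)$ are isometric. So Lemma 5 gives $C\cup D_{\{\pm1\}}\approx C'\cup D$, for a suitable orientation of $C'$. Let $Q$ be the smooth cap obtained by blowing up the singular point of $C'$ by $-C$. Using Lemma 4, (\ref{funct}) and (\ref{sphere}), we find
$$Y_0\approx C\cup(-C)\approx(C\cup D_{\{\pm1\}})\#(-C)\approx(C'\cup D)\#(-C)=Q\cup D\approx S^4\#Q.$$
\qed

\st{Definition 4} The {\it standard slice} $X(a,b,g)$ is the round $S^4$ blown up by $a$ copies of $P$, $b$ copies of $-P$, and $g$ copies of $Q$.

\medskip
As a manifold it is $a\,\CP^2\,\#\,b\,(-\CP^2)\,\#\,g\,(S^2\times S^2)$. Since $Y_0\approx-Y_0$, any $Q$ may be replaced by $-Q$. In particular $-X(a,b,g)\approx X(b,a,g)$.

\section{Positive $h$-cobordisms}

An $h$-cobordism from a closed oriented simply connected four-manifold $X$ to itself induces an isometry of the intersection form on $H_2(X)$. We call it positive if it is a positive cobordism.

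\st{Theorem 3} {\it Let $X=X(a,a,g)$ with $g\geq2$. Every isometry of $H_2(X)$ is induced by a positive $h$-cobordism from $X$ to itself.}

\medskip
Write $H_2(X)=I\oplus H_1\oplus\dots\oplus H_g$. Here $I$ has an orthogonal basis $e_k,f_k$ $(1\le k\le a)$ with $e_k^2=1=-f_k^2$. The summand $H_i$ has a basis $x_i,y_i$ with $x_i^2=y_i^2=0$ and $x_i\cdot y_i=1$. If $x^2=0$, $x\cdot w=0$ and $w^2$ is even, the Eichler transformation
$$E(x,w)v=v+(v\cdot x)w-(v\cdot w)x-\tfrac12w^2(v\cdot x)x$$
is an isometry, and $E(x,w)E(x,w')=E(x,w+w')$. We call the following isometries {\it elementary}:

\smallskip
\noindent (a) the change of sign of one $e_k$ or $f_k$, and the isometries of one $H_i$;

\noindent (b) $E(x,x')$, where $x\in\{x_i,y_i\}$, and $x'$ is $x_j$ or $y_j$ with $j\neq i$, or is $e_k\pm f_l$.

\st{Lemma 6} {\it Every elementary isometry is induced by a positive $h$-cobordism.}

\pf{Proof} Blowing up an $h$-cobordism along an arc between its two ends gives an $h$-cobordism, whose isometry is extended by the identity. By Theorem 2, we may therefore omit the caps which are not involved.

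The isometries (a) are induced by orientation-preserving Riemannian isometries of $\CP^2$ and $S^2\times S^2$. These are complex conjugation, the exchange of the factors, and the product of the antipodal maps. So (a) follows from Proposition 1.

For (b), let $B$ be $S^2\times[0,1]$ with an open ball removed, with the metric of Observation 2. Let $V_1\in\{Y_0,Y_1\}$ and $V_2=Y_0$. For $i=1,2$, pull back to $B$ the $S^2$-bundle $V_i\to S^2$, with its structure group reduced to the circle. Call the result $Z_i$. Choose a connection which is pulled back from $S^2$ near the two ends, and is flat near the third boundary sphere. By Lemma 3, $Z_i$ is a positive cobordism. Its boundary consists of two copies $V_i,V_i'$ and a product $S^2\times S^2$.

Glue $Z_1$ to $Z_2$ along these products, exchanging base and fibre, compatibly with the orientations. The radii can be matched by Lemma 1. We obtain a simply connected positive cobordism $Z$ with four boundary components.

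Let $\xi_i$ be the fibre class of $Z_i$. The section given by the north pole defines classes $\eta_i,\eta_i',\zeta_i$ over the three boundary spheres, with $\eta_i'=\eta_i+\zeta_i$. The group $H_2(Z_i)$ is free on $\xi_i,\eta_i,\zeta_i$, and the gluing imposes $\zeta_1=\pm\xi_2$ and $\zeta_2=\pm\xi_1$. Thus both $V_1\sqcup V_2$ and $V_1'\sqcup V_2'$ map isomorphically onto $H_2(Z)$. The resulting automorphism of $H_2(V_1)\oplus H_2(V_2)$ is
$$\xi_i\mapsto\xi_i,\qquad\eta_1\mapsto\eta_1\pm\xi_2,\qquad\eta_2\mapsto\eta_2\pm\xi_1.$$
It is an isometry, because the kernel of $H_2(\partial Z)\to H_2(Z)$ is isotropic. Hence it equals $E(\xi_2,\xi_1)^{\pm1}$.

It remains to merge the boundary components. Choose an arc in $Z$ from $V_1$ to $V_2$ and blow it up by $Q$. These two slices become $V_1\#Q$ and
$$V_2\#(-Q)\approx S^4\#Q\#(-Q).$$
The last slice bounds the positive cobordism $U\cong Q\times[0,1]$ obtained by blowing up a diameter of $D^5$. Close off this boundary component with $U$.

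The blow-up adds a summand $H_2(Q)$ to $H_2(Z)$. Each of the two summands of $H_2(\partial U)$ maps isomorphically onto $H_2(U)$. By the Mayer--Vietoris sequence, attaching $U$ therefore identifies the new summand with $H_2(V_2)$. As the kernel of $H_2(\partial U)\to H_2(U)$ is isotropic, this identifies $H_2(V_1\#Q)$ isometrically with $H_2(V_1)\oplus H_2(V_2)$, respecting the summands.

Do the same with $V_1'$ and $V_2'$. The result $Z'$ is a simply connected positive cobordism from $V_1\#Q$ to itself, and both boundary components map isomorphically onto $H_2(Z')=H_2(Z)$. The two relative homology groups thus vanish in degrees at most two, and by duality in all degrees. So $Z'$ is an $h$-cobordism.

By Proposition 1, $V_1\#Q$ is equivalent to $X(0,0,2)$ or $X(1,1,1)$. Up to isometries of type (a) on either side, $Z'$ induces $E(\xi_2,\xi_1)^{\pm1}$. Those isometries act transitively on the primitive isotropic vectors of each $H_2(V_i)$. Composing with the cobordisms for (a), we obtain all of (b). \qed

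The next lemma is of a classical kind; compare [W2].

\st{Lemma 7} {\it For $g\geq2$, the elementary isometries generate the isometry group of $I\oplus H_1\oplus\dots\oplus H_g$.}

\pf{Proof} Let ${\cal G}$ be the group they generate. The vectors of even square in $I$ are spanned by the $e_k\pm f_l$. So ${\cal G}$ contains $E(x_i,w)$ and $E(y_i,w)$ for every $w\perp H_i$ of even square.

Let $I'$ be spanned by some of the basis vectors of $I$. We work in $L'=I'\oplus H_1\oplus\dots\oplus H_g$, using only transformations which fix the other basis vectors. Let $N$ be the orthogonal complement of $H_1$ in $L'$, and $N_0\subset N$ the subgroup of vectors of even square.

Let $v\in L'$ be primitive. Represent its component $px_1+qy_1+rx_2+sy_2$ by the matrix $\left(\begin{smallmatrix}r&p\\-q&s\end{smallmatrix}\right)$. The transformations (b) within $H_1\oplus H_2$ are the elementary row and column operations. Diagonalizing, we move $v$ into $N$.

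Then $v\cdot N_0=d\,\Z$, where $d=2$ if $N$ is odd and $v$ is characteristic, and $d=1$ otherwise. A suitable $E(y_1,w)$ moves $v$ to $v+dy_1$, and $E(x_1,w')$ moves this to $v+dw'+dy_1+cx_1$ for some integer $c$. Comparing squares, we conclude:
\begin{equation}\label{move}
v\mbox{ can be moved to }v'+dy_1\mbox{ whenever }v'\in v+dN_0\mbox{ and }v'^2=v^2.
\end{equation}

Let $A$ be an isometry of $L'$ and $e$ a basis vector of $I'$. Move $Ae$ to $v\in N$. The number $d$ is the same for $v$ and $e$. If $d=1$, then $e\in v+N_0$. If $d=2$, then $I'=\Z e$ and $v\equiv e$ modulo $2N$, so one of $\pm e$ lies in $v+2N_0$. By (\ref{move}) and a change of sign, both $v$ and $e$ can be moved to $e+dy_1$. We may thus assume $Ae=e$, and remove $e$ from $I'$. Eventually $I'=0$.

Now (\ref{move}), with $v'=0$, lets us assume $Ay_1=y_1$. Then $Ax_1=x_1+w+cy_1$ with $w\in N$, and $E(y_1,-w)$ moves it to $x_1$ while fixing $y_1$. This removes $H_1$. Repeating the step leaves an isometry of $H_g$, which is elementary. \qed

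\pf{Proof of Theorem 3} Positive $h$-cobordisms can be composed and reversed, so the isometries they induce form a group. Apply Lemmas 6 and 7. \qed

Kreck [K] proved that two smooth $h$-cobordisms between fixed closed oriented simply connected four-manifolds are diffeomorphic relative to the boundary if they induce the same isometry. This gives

\st{Corollary 3} {\it For $g\geq2$, the mapping cylinder of any orientation-preserving diffeomorphism of $X(a,a,g)$ admits the structure of a positive cobordism from $X(a,a,g)$ to itself.}

\section{Decomposition of five-manifolds}

We call a positive cobordism {\it standard} if it is a manifold and all its boundary slices are equivalent to standard slices. Let $N_0=S^2\times D^3$, and let $N_1$ be the nontrivial linear $D^3$-bundle over $S^2$. Both are standard. For $N_0$, use a concave profile on $D^3$, Observation 1 and Proposition 1. The bundle $N_1\cong P\times[0,1]$ is the blow-up of a diameter of $D^5$. Their boundary slices are $X(0,0,1)$ and $X(1,1,0)$.

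\st{Lemma 8} {\it Let $W$ be a standard cobordism, possibly disconnected. If a 1-handle is attached between two distinct boundary components, the result is standard. The numbers $a,b,g$ of the two components add, when they are oriented compatibly with the handle.}

\pf{Proof} The sphere $S^5$ with three discs removed is the union of two copies of $S^4\times[0,1]$ and a 1-handle joining their upper ends. It is positive by Observation 2. Blow up vertical arcs in the two copies by the caps of the two given slices. The result is the trace of the required handle attachment, and we glue it to $W$. \qed

The following splitting is well known; compare [Ca].

\st{Lemma 9} {\it Let $M$ be a closed connected five-manifold whose fundamental group is free of rank $r$. There are disjoint closed simply connected hypersurfaces $X_1,\dots,X_r$ such that the manifold $M'$ obtained by cutting along them is connected and simply connected.}

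\pf{Proof} Take a map to a wedge of $r$ circles which is an isomorphism on $\pi_1$. Let $X$ be the preimage of one regular value in each circle. It is two-sided, and every loop in $X$ or in $M\setminus X$ is contractible in $M$.

Choose disjoint circles in $X$ which normally generate the fundamental groups of its components. They bound disjoint embedded discs in $M$ transverse to $X$. Some innermost subdisc $\Delta$ meets $X$ only in $\partial\Delta$. Transfer a thin neighbourhood of $\Delta$ to the other side of $X$. This performs surgery on $X$ along $\partial\Delta$, and so divides the fundamental group of that component by $\partial\Delta$. It preserves the stated property of loops, and removes one circle of intersection with the discs.

After finitely many steps all components of $X$ are simply connected. By van Kampen's theorem the fundamental groups of the complementary components inject into $\pi_1(M)$, so they are trivial. Discard the components of $X$ corresponding to a maximal tree of the dual graph. \qed

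\pf{Proof of Theorem 1, (3)$\Rightarrow$(1)} Choose $X_1,\dots,X_r$ as in Lemma 9. We first make them diffeomorphic to standard slices. Given an embedded two-sphere in $M'$, we may tube $X_i$ to the boundary of its tubular neighbourhood. This adds a summand $Y_0$ or $Y_1$, according to the normal bundle, and preserves the conclusion of Lemma 9. Unknotted spheres provide any number of summands $Y_0$.

If $w_2(M)=0$, then $X_i$ is spin and has signature zero by (3). So its intersection form is a sum of hyperbolic planes. If $w_2(M)\neq0$, then $M'$ is not spin, since $H^2(M,M';\Z_2)=\bigoplus H^1(X_i;\Z_2)=0$. It then contains a sphere with nontrivial normal bundle. Adding a summand $Y_1$ makes the form of $X_i$ odd and indefinite, hence diagonal. By Wall [W1], closed simply connected four-manifolds with isometric forms become diffeomorphic after adding copies of $S^2\times S^2$. In both cases we may therefore assume that each $X_i$ is diffeomorphic to a standard slice.

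Take disjoint product neighbourhoods $X_i\times[-1,1]$ in $M$, together with a further disc $D^5$. Their union is a standard cobordism with $2r+1$ boundary components. Join these components by $2r$ one-handles inside $M'$, obtaining $M_1\subset M$ with connected boundary. By Lemma 8, $M_1$ is standard. Both $\partial M_1$ and the closure $W$ of $M\setminus M_1$ are simply connected.

Handle trading in dimension five [Mi, Theorem 8.1], applied from both sides, gives a decomposition of $W$ relative to $\partial M_1$ with only 2-handles, 3-handles and one 5-handle. Add two cancelling pairs of 2- and 3-handles. Let $M_2$ be the union of $M_1$ and all 2-handles, and let $V$ be the union of the remaining handles.

Any system of disjoint circles in a simply connected four-manifold is isotopic to a trivial one. Hence $M_2$ is the boundary connected sum of $M_1$ with copies of $N_0$ and $N_1$, including two copies of $N_0$ from the cancelling pairs. By Lemma 8, $M_2$ is standard, with boundary $X(a,b,g)$ and $g\geq2$. This manifold also bounds the oriented manifold $V$. So its signature vanishes, and $a=b$.

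Turned upside down, $V$ is a disc with 2-handles attached. It too is a boundary connected sum of copies of $N_0$ and $N_1$. Comparing second Betti numbers of the boundary, we see that there are $a+g$ summands. A summand $N_1$ occurs exactly when $\partial V$ is not spin, that is, when $a>0$. A handle slide gives $N_1\natural N_1\cong N_1\natural N_0$. Thus $V$ is diffeomorphic to the sum of $a$ copies of $N_1$ and $g$ copies of $N_0$. By Lemma 8, it is a positive cobordism with boundary slice $X(a,a,g)$, for either orientation.

Consequently $M$ is obtained by gluing the positive cobordisms $M_2$ and $V$ along a diffeomorphism of $X(a,a,g)$, which we may take to preserve orientation. Insert its mapping cylinder between them, with the metric of Corollary 3. The union is diffeomorphic to $M$ and has positive bi-Ricci curvature. \qed

\st{Remark 2} Theorem 1 does not decide which five-manifolds with torsion in the fundamental group admit positive bi-Ricci curvature before passing to a covering. Nor does it settle dimensions four and six of the problem in [ShY2]. In dimension six, the hypersurfaces corresponding to those of Lemma 9 can have unavoidable torsion in their homology, and further caps would be needed.

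\end{document}
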